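\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\g}{\mathfrak g}
\newcommand{\hg}{\widehat{\mathfrak g}}
\newcommand{\C}{\mathbf C}
\newcommand{\Z}{\mathbf Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}
\newcommand{\Bun}{\mathrm{Bun}}
\newcommand{\Eis}{\mathrm{Eis}}
\newcommand{\CT}{\mathrm{CT}}
\newcommand{\Hk}{\mathrm{Hk}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\title{\bf Admissible Representations and Theta Sheaves\\ on the Moduli of Bundles}
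\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We determine the structure of the $\cD$-module that Kac--Wakimoto admissible representations define on the moduli stack of parabolic $G$-bundles, for every simple group, admissible level and curve. It is semisimple, has regular singularities and is of geometric origin. Its simple summands come from a finite list of theta sheaves, which we classify and construct as the top cohomology of Eisenstein series. If the denominator of the level is prime to the order of the centre of $G$, there is exactly one theta sheaf.
\end{abstract}

\section{Introduction}

In this paper we identify the $\cD$-module that Feigin and Malikov \cite{FM} attached to admissible representations. The data are a smooth projective curve $X$ of genus $g$, a simply connected simple group $G$, and admissible highest weights $\lambda=(\lambda_1,\dots,\lambda_m)$ of level $k$, placed at points of $X$. The spaces of coinvariants form a twisted $\cD$-module $\Delta(\lambda)$ on the moduli stack of parabolic $G$-bundles. Feigin and Malikov treated $G=SL_2$. They found that $\Delta(\lambda)$ has finite rank away from a set of exceptional bundles, and they calculated this rank. On the sphere they conjectured that all horizontal sections are given by integrals.

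At a positive integer level the answer is classical. The weights define a line bundle $\cL_\lambda$, and
\begin{equation}\label{classical}
\Delta(\lambda)\cong\cL_\lambda\otimes\Gamma(\cL_\lambda)^* .
\end{equation}
This is the theorem that conformal blocks are non-abelian theta functions \cite{BL,Fa,KNR,LS}. At a fractional level there is no such line bundle, and $\Delta(\lambda)$ has singularities and monodromy. We show that (\ref{classical}) nevertheless survives:
\begin{equation}\label{new}
\Delta(\lambda)\cong\bigoplus_{\Theta}\Theta_\lambda\otimes\Gamma(\Theta_\lambda)^* .
\end{equation}
Here $\Theta$ runs through a finite set of simple twisted $\cD$-modules on $\Bun_G$, which we call {\em theta sheaves}. The simple module $\Theta_\lambda$ is obtained from $\Theta$ by explicit integral transforms at the marked points. The theta sheaves have the following properties.

(i) They depend only on $k$ modulo $\Z$. Their number is $|A|^{2g+1}$ for an explicit finite group $A$. If the denominator $q$ of $k$ is prime to the order of the centre of $G$, then $A$ is trivial and $\Delta(\lambda)$ is a sum of copies of one simple module.

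(ii) They are characterized by a condition on Hecke modifications. Every holonomic module satisfying this condition is a direct sum of theta sheaves.

(iii) Each is the top cohomology of the Eisenstein series of a local system with finite monodromy on $\Bun_T$.

Thus $\Delta(\lambda)$ is semisimple, has regular singularities and is of geometric origin. As functions of the bundle, admissible conformal blocks in any genus are periods. The precise statements are Theorems \ref{main1} and \ref{main2}. We keep the pointed curve fixed, so we do not treat the Knizhnik--Zamolodchikov directions or the particular integrals of \cite{FM}. Nor do we calculate $\dim\Gamma(\Theta_\lambda)$.

Property (iii) explains the name. Kubota \cite{Ku} and Kazhdan--Patterson \cite{KP} defined theta functions on $q$-fold covering groups as residues of Eisenstein series, and top cohomology is the geometric counterpart of the leading residue. In this language (ii) is a multiplicity one theorem.

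The proof has three steps. First, admissibility makes the constant term of a $\cD$-module periodic under a lattice of translations, up to a cohomological shift. Second, the constant term cannot vanish, because on a cuspidal object this shift would contradict Artin's vanishing theorem. Third, we compute the leading term of the scalar product of two Eisenstein series. With Hodge theory this puts the constant term in a single degree, and it then gives semisimplicity and uniqueness together.

We rely on Arakawa's results on admissible representations \cite{A1,A2,A3}. In genus one, Arakawa, van Ekeren and Li \cite{AEL} proved that conformal blocks are holonomic and are spanned by trace functions; see \cite{AL,SYZ} for other recent work on coinvariants. Lysenko constructed theta sheaves for the double cover of the symplectic group on any curve \cite{L1}, and for covers of $SL_2$ on the projective line \cite{L2}. We know of no earlier general result on semisimplicity, uniqueness or geometric origin at a fractional level in higher genus.

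Several ideas are borrowed. Geometric Eisenstein series are those of \cite{BG}, twisted as in \cite{L2}. Section \ref{eis} is modelled on the Maass--Selberg relations and the Gindikin--Karpelevich formula for covering groups \cite{KP}, and vanishing by torus equivariance is used as in \cite{FL,L2}. The separation of integral from non-integral reflections follows \cite{LY}. The use of affineness in \ref{nonvan} is close to Beraldo's proof that cuspidal $\cD$-modules are tempered \cite{Be}. The local systems of \ref{periodic} are versions of the Heisenberg local system of \cite{BFS}.

\section{Notations and known results}

\subsection{Root data}\label{roots}
Let $G$ be a simply connected simple group over $\C$ with Lie algebra $\g$. Fix a maximal torus and a Borel subgroup $T\subset B$. Let $N$ be the unipotent radical of $B$ and $n=\dim N$. The symbols $W,w_0,\rho$ and $Q^\vee\subset P^\vee$ have their usual meaning. The invariant form is normalized by $(\alpha^\vee,\alpha^\vee)=2$ for long roots $\alpha$.

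Fix a rational number $k$ with denominator $q$. For a root $\alpha$ let $q_\alpha$ be the denominator of $k(\alpha^\vee,\alpha^\vee)/2$. The vectors $q_\alpha\alpha^\vee$ form an irreducible root system with Weyl group $W$ and simple roots $q_i\alpha_i^\vee$. Its root and weight lattices are
\[
Q_k=\{\nu\in Q^\vee:\ k(\nu,P^\vee)\subset\Z\},\qquad
P_k=\{\mu\in P^\vee:\ k(\mu,Q^\vee)\subset\Z\}.
\]
In particular $w\mu-\mu\in Q_k$ for $\mu\in P_k$. Put
\[A=(P_k\cap Q^\vee)/Q_k .\]
This group is trivial if $q$ is prime to the order of the centre of $G$. Write $|\nu|$ and $|\nu|_k$ for the sums of the coordinates of $\nu$ in the bases $\alpha_i^\vee$ and $q_i\alpha_i^\vee$, and put
\[\epsilon(\nu)=2|\nu|+2|\nu|_k .\]

Let $\widehat W=W\ltimes Q^\vee$ be the affine Weyl group, $t_\nu$ the class of $z^\nu\in G((z))$, and $\widehat Q$ the affine root lattice. The simple affine root of a simple reflection $s$ is $\alpha_s$. A real root $\alpha+j\delta$ is called {\em integral} if its coroot is integral on $k\Lambda_0$, that is, if $q_\alpha$ divides $j$. The reflections in integral roots generate the irreducible affine Weyl group $W_k=W\ltimes Q_k$.

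Let $\ell_k(w)$ be the number of positive integral roots that $w$ makes negative. Call $y$ {\em minimal} if $\ell_k(y)=0$. Each coset $wW_k$ contains exactly one minimal element. For dominant $\nu\in Q_k$,
\begin{equation}\label{lengths}
\ell(t_{\pm\nu})=2|\nu|,\qquad \ell_k(t_{\pm\nu})=2|\nu|_k .
\end{equation}

\subsection{Admissible representations}\label{reps}
Let $M(\lambda)$ and $L(\lambda)$ be the Verma module over $\hg$ and its simple quotient. Suppose that $k$ is an admissible level. By an {\em admissible weight} we mean a weight $\lambda$ such that $L(\lambda)$ is a module over the simple vertex algebra $L(k\Lambda_0)$. It is {\em ordinary} if its restriction to $\g$ is dominant integral. We use the following results.

(a) Admissible weights are regular dominant. They are exactly the weights $y\cdot\lambda^0$, where $\lambda^0$ is ordinary and $y$ is a minimal element of $W\ltimes P^\vee$ \cite{KW,A2}.

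(b) For admissible $\lambda$, the maximal submodule of $M(\lambda)$ is the sum of the images of the $M(s_\beta\cdot\lambda)$, where $\beta$ runs through the simple roots of the integral root system of $\lambda$ \cite{KW}.

(c) The associated variety of $L(k\Lambda_0)$ lies in the nilpotent cone \cite{A1}.

(d) Let $s$ be a simple reflection with Chevalley generators $e_s,f_s$. For a module $V$ let $T_sV$ be $V[f_s^{-1}]/V$, twisted by a representative of $s$. If $\la\lambda,\alpha_s^\vee\ra\notin\Z$, then $T_sM(\lambda)\cong M(s\cdot\lambda)$ and $T_sL(\lambda)\cong L(s\cdot\lambda)$ \cite{A3}.

\subsection{Twisted $\cD$-modules}\label{dmod}
A {\em twist} is a formal product of rational powers of line bundles. Twisted $\cD$-modules can be viewed as $\cD$-modules on a gerbe of roots of these bundles. We identify the categories for twists whose exponents differ by integers.

Apart from localizations of Verma modules, all our $\cD$-modules are holonomic. They are not assumed regular. We write the six operations as for constructible sheaves, so that $\cD$-modules correspond to perverse sheaves. The symbols $H^j$ and $D^{\le j}$ refer to this $t$-structure, and stalks are $*$-restrictions to points. A {\em local system} is a regular $\cO$-coherent $\cD$-module. Two standard facts will be needed.

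(a) For a fibration in flag varieties, the modules that are pull-backs, locally on the base, form a Serre subcategory. A module belongs to it if and only if its restrictions to the fibres have $\cO$-coherent cohomology. This follows from \cite[4.2]{BBD} by stratifying the base, since the fibres are projective and simply connected.

(b) Let $f:Y'\to Y$ be a schematic morphism of finite type, with $Y'$ smooth and $Y$ the quotient of a scheme of finite type by a connected group. Let $\cH$ be a local system with finite monodromy on $Y'$. Then each simple constituent of $H^jf_!\cH$ is isomorphic to its {\em Hermitian dual}, the complex conjugate of its Verdier dual. Indeed, one may pull back to the scheme. By \cite{Sa} the constituent is the intermediate extension of an irreducible summand of a polarizable variation of Hodge structure. By \cite[1.13]{De} this summand has an invariant non-degenerate Hermitian form.

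\subsection{Bundles}\label{bundles}
Let $X$ be a smooth connected projective curve of genus $g$. We need the analogue of vector bundles with a fixed determinant that may be non-trivial. Let $Z_G$ be the centre of $G$, and fix a $T/Z_G$-bundle on $X$, called the {\em type}. For $T\subset K\subset G$, let $\Bun_K$ classify $(K\times T)/Z_G$-bundles whose $T/Z_G$-bundle, induced by the second factor, is identified with the type. The trivial type gives the usual $\Bun_K$, and for any type we speak simply of $K$-bundles.

Let $\cL$ be the line bundle of level one on $\Bun_G$ \cite{LS,BLS}. Its pull-backs are denoted by the same letter. Unless stated otherwise, $\cD$-modules are twisted by $\cL^k$. For a standard parabolic subgroup $P$ with Levi subgroup $L$ we have
\[\Bun_G\stackrel{a}{\longleftarrow}\Bun_P\stackrel{b}{\longrightarrow}\Bun_L,\qquad a^*\cL\cong b^*\cL .\]

A $T$-bundle $\cT$ has {\em degree} $\mu$ if the line bundle of each root $\alpha$ has degree $-\la\alpha,\mu\ra$. The degrees fill one coset of $Q^\vee$ in $P^\vee$. They label the components $\Bun_T^\mu$ and $\Bun_B^\mu$, which are of finite type. Put $d_T=\dim\Bun_T$.

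Call $\mu$ {\em deep} if all $\la\alpha_i,\mu\ra$ are large in terms of $G,g,q$. In that case $a$ is smooth on $\Bun_B^\mu$, of relative dimension $2|\mu|-n(g-1)$, and the fibres of $b$ are affine spaces. On $\Bun_B^{w_0\mu}$ the fibres of $b$ are classifying stacks of unipotent groups of dimension $2|\mu|-n(g-1)$.

Among the degrees that lie in $P_k$, fix a set $\Xi$ of deep representatives of the classes modulo $Q_k$. It has $|A|$ elements or is empty. For the trivial type it has $|A|$ elements.

\subsection{Intertwining functors}\label{intertw}
Let $\cB$ classify triples consisting of a point $x\in X$, a $G$-bundle and a $B$-reduction at $x$. Let $\cB_x$ be its fibre over $x$. A weight $\chi\in\Z\Lambda_0+\widehat Q$ defines a line bundle $\cL_\chi$ on $\cB$, with $\cL_{\Lambda_0}=\cL$. A rational $\chi$ defines a twist. Each simple affine reflection $s$ defines a $\mathbf P^1$-fibration $\pi_s$ of $\cB$, and $\cL_\chi$ has degree $\la\chi,\alpha_s^\vee\ra$ on its fibres.

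For $w\in\widehat W$ let $p_1,p_2:\Hk_w\to\cB$ be the Hecke correspondence of relative position $w$. Its fibres are affine spaces of dimension $\ell(w)$, and $p_2^*\cL_\chi\cong p_1^*\cL_{w\chi}$. Invertible functions on these stacks, and on their analogues for $P$ and $L$, are locally constant. So such isomorphisms are unique up to scalars. Put
\[K_w=p_{1!}p_2^*,\qquad J_w=K_w[\ell(w)] .\]
These functors change the twist $\chi$ to $w\chi$. The following properties reduce to calculations on $\mathbf P^1$, see \cite{BB,LY}. They hold for Levi subgroups as well.

(J1) $J_wJ_{w'}\cong J_{ww'}$ if the lengths add.

(J2) If $\la\chi,\alpha_s^\vee\ra\notin\Z$, then $J_s\cong p_{1*}p_2^*[1]$. The latter functor is an exact equivalence on all $\cD$-modules, and its square is the identity.

(J3) Let $\la\chi,\alpha_s^\vee\ra\in\Z$. Call a module {\em $s$-constant} if it is, locally on the base, a pull-back under $\pi_s$. Then $J_s$ sends $D^{\le0}$ to $D^{\le1}$. For a module $F$, the module $H^1J_sF$ is its maximal $s$-constant quotient. If $F$ is $s$-constant, then $J_sF\cong F[-1]$. Conversely, $H^0J_sF=0$ implies that $F$ is $s$-constant.

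(J4) $J_w$ is invertible. The stalk of $J_w^{-1}F$ at $\xi\in\cB_x$ is $R\Gamma(S,\cK\otimes h^*F)$. Here $S$ is the projective variety of modifications of $\xi$ in position $\le w^{-1}$, and $h:S\to\cB_x$ is the natural map. The kernel $\cK$ is the $*$-extension of a rank one module on the open cell, and it lies in degree $0$.

\section{Admissible $\cD$-modules}

\subsection{The category $\cA$}
In this subsection $k$ is any rational number.

{\bf Definition.} A holonomic module $F$ on $\cB$ is {\em admissible} if $J_yF$ is $s$-constant whenever $y\in\widehat W$ is minimal and $y^{-1}\alpha_s$ is integral. A module on $\Bun_G$ is admissible if its pull-back to $\cB$ is. The admissible modules on $\Bun_G$ form the category $\cA$. $\Box$

\bigskip

By (J2) and \ref{dmod}(a), $\cA$ is a Serre subcategory. It depends only on $k$ modulo $\Z$.

\begin{lemma}\label{gallery}
(i) The roots $\beta=y^{-1}\alpha_s$ in the definition are exactly the simple integral roots. The condition imposed by $(y,s)$ depends only on $\beta$.

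(ii) If $F$ is admissible and $w\in W_k$, then $J_wF\cong F[-\ell_k(w)]$.

(iii) Let $F\in D^{\le0}$ be arbitrary and let $w\in W_k$ have infinite order. Then $J_wF\in D^{\le\ell_k(w)}$, and $H^{\ell_k(w)}J_wF$ is admissible.
\end{lemma}

{\bf Proof.} Let $y$ be minimal and $\beta=y^{-1}\alpha_s$. If $\beta$ is not integral, then $sy$ is minimal, and $J_sJ_y\cong J_{sy}$ by (J1) and (J2). If $\beta$ is integral, it is positive, and it is the only positive integral root made negative by $sy=ys_\beta$. Hence it is a simple integral root.

Suppose that $(y',s')$ gives the same integral $\beta$, and put $v=y'y^{-1}$. Then $v$ keeps positive all positive roots that are integral for $yk\Lambda_0$. So $J_v$ is an exact equivalence for that twist, and $J_vJ_y\cong J_{y'}$. Since $v\alpha_s=\alpha_{s'}$, (J1) gives $J_{s'}J_v\cong J_vJ_s$. By the criterion in (J3) the two conditions are equivalent.

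Now read a reduced word from right to left. Write the current element as $w=yu$, with $y$ minimal and $u\in W_k$. Passing to $sw>w$ has one of two effects. If $\beta=y^{-1}\alpha_s$ is not integral, then $y$ becomes $sy$ and $\ell_k$ is unchanged. If $\beta$ is integral, then $y$ is unchanged, $u$ becomes $s_\beta u$, and $\ell_k$ grows by one. For admissible $F$, induction with (J3) gives $J_wF\cong J_yF[-\ell_k(w)]$. This proves (ii).

For $F\in D^{\le0}$ the same induction gives $J_wF\in D^{\le\ell_k(w)}$ and $H^{\ell_k(w)}J_wF\cong J_yF_w$. Here $F_w$ is a quotient of $H^0F$ that satisfies the conditions for all $\beta$ met so far. An element of infinite order in $W_k$ involves every simple reflection of $W_k$. So every simple integral root is met, which proves (iii) and the rest of (i). $\Box$

\subsection{Localization of admissible representations}\label{local}
Let $k$ be admissible. Fix distinct points $x_1,\dots,x_m$, $m\ge1$, and highest weight modules $V_i$ of level $k$ and highest weights $\lambda_i$. For a bundle $E$ let $\g_{\rm out}$ be the Lie algebra of sections of its adjoint bundle over $X\setminus\{x_i\}$. The coinvariants $(V_1\otimes\dots\otimes V_m)_{\g_{\rm out}}$ form a $\cD$-module $\Delta(V_1,\dots,V_m)$ on the stack of bundles with $B$-reductions at the $x_i$, see \cite{FM,BD,FB}. Its twist $\cL_\lambda$ is determined by the weights.

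The functor $\Delta$ is right exact. On Verma modules it gives the sheaf of twisted differential operators, so that
\begin{equation}\label{verma}
\Hom\bigl(\Delta(M(\lambda_1),\dots,M(\lambda_m)),F\bigr)=\Gamma(F)
\end{equation}
for a module $F$ with twist $\cL_\lambda$. Put $\Delta(\lambda)=\Delta(L(\lambda_1),\dots,L(\lambda_m))$. Intertwining functors act at each marked point, and those at different points commute.

\begin{lemma}\label{twisting}
If $\la\lambda_i,\alpha_s^\vee\ra\notin\Z$, then $J_s$ applied at $x_i$ sends $\Delta(\dots,V_i,\dots)$ to $\Delta(\dots,T_sV_i,\dots)$.
\end{lemma}

{\bf Proof.} Pass to bundles trivialized on the formal disc at $x_i$. The points in position $s$ relative to $\xi$ are $\xi\exp(ce_s)\dot s$, where $c\in\C$ and $\dot s$ represents $s$. Let $V'$ be $V_i$ twisted by $\dot s$. Pulling $\Delta$ back by this map replaces $V_i$ with $V'[c]$. Here $\hg$ acts through ${\rm Ad}\exp(-ce_s)$, and differentiation in $c$ acts by $\partial_c+e_s$.

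By (J2), $J_s$ is the cokernel of this operator, and cokernels commute with coinvariants. The operator $e_s$ is injective on $V'$. The map $c^jv\mapsto(-1)^jj!\,e_s^{-j-1}v$ identifies the cokernel on $V'[c]$ with the $\hg$-module $V'[e_s^{-1}]/V'=T_sV_i$. $\Box$

\bigskip

An element $\gamma\in W\ltimes P^\vee$ of length zero normalizes the Iwahori subgroup. It defines an isomorphism between stacks of parabolic bundles of two types, and this isomorphism replaces $L(\lambda_i)$ by $L(\gamma\cdot\lambda_i)$. We denote it by $J_\gamma$, so that $J_y$ is defined for all $y\in W\ltimes P^\vee$. Write admissible weights as $\lambda_i=y_i\cdot\lambda_i^0$ according to \ref{reps}(a). Lemma \ref{twisting} and \ref{reps}(d) give
\begin{equation}\label{reduction}
\Delta(\lambda)\cong J_{y_1}\cdots J_{y_m}\Delta(\lambda^0),
\end{equation}
where $J_{y_i}$ acts at $x_i$ and is an exact equivalence.

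\begin{proposition}\label{isadm}
If all weights are ordinary, then $\Delta(\lambda)$ is the pull-back of an admissible module on $\Bun_G$.
\end{proposition}

{\bf Proof.} Ordinary modules are $G[[z]]$-integrable, so $\Delta(\lambda)$ comes from a module $M$ on $\Bun_G$. It is coherent, being generated by the finite-dimensional top components of the $L(\lambda_i)$. The PBW filtration induces a good filtration on it.

Let $f$ be a homogeneous invariant polynomial on $\g$ of positive degree. By \ref{reps}(c), the maximal ideal of the universal vacuum module contains a homogeneous vector whose PBW symbol is a power $f^j\in{\rm Sym}(\g z^{-1})$. The field of this vector vanishes on $L(\lambda_1)$. The symbols of its modes, applied to the top component, are the Taylor coefficients at $x_1$ of $f(\varphi)^j$, where $\varphi$ is the Higgs field. So the singular support of $M$ lies in the global nilpotent cone. This cone is Lagrangian \cite{BD,Gi}, and therefore $M$ is holonomic.

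Inserting $L(k\Lambda_0)$ at a further point does not change $M$, cf.\ \cite[Chapter 10]{FB}. For the universal vacuum module this is Frobenius reciprocity. The insertion of a vector of its maximal ideal at a moving point is a section over $X\setminus\{x_i\}$. Its expansion at $x_1$ is the action of the corresponding field on $L(\lambda_1)$, so it is zero.

Thus we may assume that any given point $x$ carries an ordinary admissible weight $\lambda'$. For minimal $y$, the functor $J_y$ at $x$ replaces $L(\lambda')$ by $L(y\cdot\lambda')$. If $y^{-1}\alpha_s$ is integral, then $\la y\cdot\lambda',\alpha_s^\vee\ra$ is a non-negative integer by \ref{reps}(a). Hence $L(y\cdot\lambda')$ is integrable for the $\mathfrak{sl}_2$ of $s$, and its localization is $s$-constant on $\cB_x$. Since $J_y$ commutes with restriction to $\cB_x$, the claim follows from \ref{dmod}(a). $\Box$

\subsection{Main results}
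For $P=B$ define, on the components of degree $\mu$,
\begin{align*}
\Eis^\mu_!&=a_!b^*[\epsilon(\mu)],&\CT^\mu_*&=b_*a^![-\epsilon(\mu)],\\
\CT^\mu_!&=b_!a^*[\epsilon(\mu)],&\Eis^\mu_*&=a_*b^![-\epsilon(\mu)].
\end{align*}
In each line the first functor is left adjoint to the second. Call the simple objects of $\cA$ {\em theta sheaves}.

\begin{theorem}\label{main1}
Let $k$ be rational.

(i) Every admissible module on $\Bun_G$ is a finite direct sum of theta sheaves.

(ii) There are exactly $|\Xi|\,|A|^{2g}$ theta sheaves. For the trivial type this number is $|A|^{2g+1}$.

(iii) Every theta sheaf has the form $H^0\Eis_!^\mu\cH$ for a deep $\mu$ and an irreducible local system $\cH$ with finite monodromy, and $H^j\Eis_!^\mu\cH=0$ for $j>0$. In particular it is regular and of geometric origin.
\end{theorem}

Let $\lambda_i=y_i\cdot\lambda_i^0$ be admissible weights, and consider $\Bun_G$ for the type on which $\Delta(\lambda^0)$ lives in (\ref{reduction}). For a theta sheaf $\Theta$ on it, let $\Theta_\lambda$ be the result of applying $J_{y_1}\cdots J_{y_m}$ to its pull-back. This is a simple module, and we regard it as having twist $\cL_\lambda$.

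\begin{theorem}\label{main2}
For every admissible level and all admissible weights,
\[\Delta(\lambda)\cong\bigoplus_\Theta\Theta_\lambda\otimes\Gamma(\Theta_\lambda)^*,\]
and the spaces $\Gamma(\Theta_\lambda)$ are finite-dimensional. In particular $\Delta(\lambda)$ is semisimple, regular holonomic and of geometric origin.
\end{theorem}

The proofs are completed in Section \ref{proofs}. Until \ref{last}, $k$ is any rational number.

\section{Constant terms}

\subsection{Periodic local systems}\label{periodic}
For $\nu\in Q_k$ let $\tau_\nu$ be the automorphism $(x,\cT)\mapsto(x,\cT(-\nu x))$ of $X\times\Bun_T$. This stack maps to $\cB$, so it carries the line bundles $\cL_\chi$. Since $t_\nu\in W_k$, the weight $(t_\nu\Lambda_0-\Lambda_0)/q$ lies in $\widehat Q$. Let $\cN_\nu$ be its line bundle. Then
\begin{equation}\label{root}
\tau_\nu^*\cL\cong\cL\otimes\cN_\nu^{\,q}.
\end{equation}
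By means of (\ref{root}), $\tau_\nu^*$ acts on $\cL^k$-twisted complexes, and $\tau_\nu^*\tau_{\nu'}^*\cong\tau_{\nu+\nu'}^*$.

{\bf Definition.} A complex on $\Bun_T$ is {\em periodic} if its pull-back to $X\times\Bun_T$ is isomorphic to its image under every $\tau_\nu^*$, $\nu\in Q_k$. $\Box$

\begin{lemma}\label{heis}
(i) The cohomology modules of a periodic complex are periodic local systems with finite monodromy. They vanish on $\Bun_T^\mu$ unless $\mu\in P_k$.

(ii) For $\mu\in P_k$, exactly $|A|^{2g}$ irreducible local systems on $\Bun_T^\mu$ extend to periodic ones.
\end{lemma}

{\bf Proof.} The stack $\Bun_T^\mu$ is a $T$-gerbe over a torsor under the abelian variety ${\rm Jac}(X)\otimes Q^\vee$. The torus acts on $\cL$ by the character $\pm(\mu,\cdot)$. So non-zero twisted modules exist only for $\mu\in P_k$.

The points $\nu(x-x')$, with $\nu\in Q_k$ and $x,x'\in X$, generate the abelian variety. A periodic complex is invariant under translation by them, so its cohomology modules have no singularities. They are regular because the abelian variety is projective.

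For $\mu\in P_k$, twisted local systems are representations of a central extension $\Pi$ of $H_1(X,\Z)\otimes Q^\vee$ by the $q$-th roots of unity, the latter acting tautologically. The commutator is given by $kc_1(\cL)$:
\[[\gamma\otimes\nu,\gamma'\otimes\nu']=\exp\bigl(\pm2\pi i\,k\,(\gamma\cdot\gamma')(\nu,\nu')\bigr).\]
For each basis vector $\nu=q_i\alpha_i^\vee$, the map $x\mapsto\cT(-\nu x)$ together with (\ref{root}) gives a homomorphism $\pi_1(X)\to\Pi$. Its image lies over $H_1(X,\Z)\otimes\nu$ and so is central. These images generate a central subgroup $\Pi_0$ that maps isomorphically onto $H_1(X,\Z)\otimes Q_k$.

Periodicity forces $\Pi_0$ to act trivially. Conversely, if $\Pi_0$ acts trivially, then translations at one fixed point of $X$ extend the local system to a periodic one. The group $\Pi/\Pi_0$ is a finite central extension of $H_1(X,\Z)\otimes(Q^\vee/Q_k)$. The radical of its commutator form is $H_1(X,\Z)\otimes A$, which gives the count. $\Box$

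\subsection{Periodicity of the constant term}
Let $\cB^P$ and $\cB^L$ be the analogues of $\cB$, with reductions at $x$ to $B$ and to $B\cap L$. We have maps $a:\cB^P\to\cB$ and $b:\cB^P\to\cB^L$. Note that $\cB^T=X\times\Bun_T$ and $K^T_{t_\nu}=\tau_\nu^*$.

\begin{lemma}\label{commute}
For dominant $\nu\in Q_k$,
\[b_!a^*K_{t_\nu}\cong K^L_{t_\nu}b_!a^*,\qquad K_{t_{-\nu}}a_!b^*\cong a_!b^*K^L_{t_{-\nu}} .\]
\end{lemma}

{\bf Proof.} Let $I$ be the Iwahori subgroup, and let $I_P,I_L$ be its intersections with $P((z))$ and $L((z))$. Let $\Hk^P$ be the correspondence on $\cB^P$ defined by $I_Pz^\nu I_P$. Since $\nu$ is dominant, $Iz^\nu I/I$ is a single $N[[z]]$-orbit, and conjugation by $z^\nu$ sends $N[[z]]$ into itself. Hence
\[I_Pz^\nu I_P/I_P\cong Iz^\nu I/I,\qquad I_Pz^{-\nu}I_P/I_P\cong I_Lz^{-\nu}I_L/I_L .\]
So $\Hk^P$ is the base change of $p_1:\Hk_{t_\nu}\to\cB$ by $a$. It is also the base change of $p_2:\Hk^L_{t_\nu}\to\cB^L$ by $b$. Both formulas follow by base change. $\Box$

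\bigskip

If $F$ is the pull-back to $\cB$ of $M\in\cA$, then Lemma \ref{gallery}(ii) and (\ref{lengths}) give
\begin{equation}\label{eigen}
K_{t_\nu}F\cong F[-\epsilon(\nu)]\qquad\text{for dominant }\nu\in Q_k .
\end{equation}
Dominant elements generate $Q_k$, so Lemma \ref{commute} yields the following.

\begin{corollary}\label{isper}
For $M\in\cA$ the complex $\CT_!M$ is periodic.
\end{corollary}

We also need an easy case of the main theorem of \cite{DG}.

\begin{lemma}\label{braden}
For deep $\mu$ one has $\CT_*^\mu\cong w_0^*\,\CT_!^{w_0\mu}$.
\end{lemma}

{\bf Proof.} Let $i:\Bun_T^\mu\to\Bun_G$ be the natural map, and put $c=2|\mu|-n(g-1)$. On $\Bun_B^\mu$ we have $a^!=a^*[2c]$. A regular dominant cocharacter contracts the fibres of $b$ to the split bundles, and $a^*M$ is monodromic for this action. By the contraction principle \cite{DG}, $b_*a^*M\cong i^*M$. So the left side is $i^*[2c-\epsilon(\mu)]$. On $\Bun_B^{w_0\mu}$ the map $b$ is a gerbe under a unipotent group of dimension $c$, and $\epsilon(w_0\mu)=-\epsilon(\mu)$. So the right side is the same. $\Box$

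\subsection{Non-vanishing of the constant term}\label{nonvan}

\begin{proposition}\label{conserv}
If $M\in\cA$ is non-zero, then $\CT_!M\ne0$.
\end{proposition}

{\bf Proof.} Choose a standard parabolic $P$, possibly $G$, that is minimal with $b_!a^*M\ne0$. Suppose that $L\ne T$. By transitivity, all proper constant terms of $b_!a^*M$ vanish.

It follows that on each component of $\Bun_L$ the stalks of $b_!a^*M$ vanish outside an open substack of finite type, as in \cite{DG}. Indeed, suppose that some simple root of $L$ takes a value greater than $\max(2g-2,0)$ on the Harder--Narasimhan coweight of a bundle. Then the bundle has a reduction to a maximal parabolic subgroup of $L$ whose twisted unipotent radical has no $H^1$. The stalk at this bundle is therefore, up to shift, a stalk of a proper constant term.

Fix $x\in X$ and let $F$ be the pull-back of $b_!a^*M$ to $\cB^L_x$. By (\ref{eigen}) and Lemma \ref{commute}, $K^L_{t_\nu}F\cong F[-\epsilon(\nu)]$ for dominant $\nu\in Q_k$. Let $\eta$ be the sum of the $q_\alpha\alpha^\vee$ over the positive roots of $L$. Choose $\zeta\in Q_k$ central in $L$ such that $\zeta$ and $\eta+\zeta$ are dominant. Since $K^L_{t_{\eta+\zeta}}\cong K^L_{t_\eta}K^L_{t_\zeta}$, we get $K^L_{t_\eta}F\cong F[-\epsilon(\eta)]$. The length of $t_\eta$ for $L$ is $2|\eta|$. Hence
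\begin{equation}\label{drift}
(J^L_{t_{r\eta}})^{-1}F\cong F[2r|\eta|_k]\qquad(r\ge1),
\end{equation}
where $|\eta|_k>0$. We show that the stalks of the left side are bounded below uniformly in $r$.

Fix a point $\xi$ where the stalk of $F$ is non-zero. In the component of $\xi$ let $U$ be an open substack of finite type outside which $F$ has zero stalks. Adding a level structure of high order at a point $x'\ne x$ turns $U$ into an algebraic space $\widetilde U$ of finite type. Choose such a structure on $\xi$. All modifications at $x$ inherit it. So, in the notation of (J4), $h$ lifts to $\tilde h:h^{-1}(U)\to\widetilde U$.

The morphism $\tilde h$ is affine. Its fibres, also in families, are closed subschemes of finite type in the ind-affine ind-scheme of isomorphisms between two bundles over the affine curve $X\setminus x$. By Artin's theorem $\tilde h_!\cK\in D^{\ge0}$. The stalk at $\xi$ of the left side of (\ref{drift}) is
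\[R\Gamma_c(\widetilde U,\ \tilde h_!\cK\otimes F).\]
Its degrees are bounded below by a constant depending only on $\widetilde U$ and $F$. This contradicts (\ref{drift}) for large $r$. $\Box$

\section{Eisenstein series}\label{eis}

\subsection{The scalar product}
Let $\mu,\mu'\in P_k$ be deep. Let $\cH,\cH'$ be local systems on $\Bun_T^\mu$ and $\Bun_T^{\mu'}$, with underlying locally constant sheaves $H,H'$. Put
\[Z=\Bun_B^\mu\times_{\Bun_G}\Bun_B^{\mu'},\]
and let $\pi_1,\pi_2$ be its two maps to $\Bun_T$. The twists of $\pi_1^*H$ and $\pi_2^*H'$ are identified through $\Bun_G$.

\begin{proposition}\label{scalar}
(i) $\Ext^j(\Eis_!^\mu\cH,\Eis_*^{\mu'}\cH')=0$ for $j<0$. It also vanishes for $j=0$ unless $\mu-\mu'\in Q_k$.

(ii) If $\mu-\mu'\in Q_k$, there is a smooth locally closed substack $Z^\circ\subset Z$, independent of $\cH$ and $\cH'$, with
\[\Hom(\Eis_!^\mu\cH,\Eis_*^{\mu'}\cH')\cong\Hom_{Z^\circ}(\pi_1^*H,\pi_2^*H').\]
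On $Z^\circ$ both $\pi_1$ and $\pi_2$ are smooth and surjective, with connected fibres.
\end{proposition}

{\bf Proof.} Put $V=\pi_1^*H\otimes\pi_2^*(H')^*$ and
\[d=d_T+|\mu+\mu'|+|\mu+\mu'|_k .\]
Base change and Verdier duality give
\begin{equation}\label{ext}
\Ext^j(\Eis_!^\mu\cH,\Eis_*^{\mu'}\cH')\cong H_c^{2d-j}(Z,V)^* .
\end{equation}

{\bf A. Stratification.} Let $Z_w$, $w\in W$, be the locus where the second reduction lies in the cell $BwB/B$ relative to the first at the generic point of $X$. Let $\cT,\cT'$ be the two $T$-bundles. For each dominant weight $\omega$, the extremal Pl\"ucker coordinate is a non-zero map of line bundles $\cT'_\omega\to\cT_{w\omega}$. The zeros of these maps form a divisor $D=\sum\nu_xx$, where each $\nu_x$ is a sum of simple coroots. We have $\cT'(D)\cong w^{-1}\cT$, so $D$ has degree $\theta_w=\mu'-w^{-1}\mu$. Outside the support of $D$ the second reduction stays in the cell.

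{\bf B. The fibres.} We describe the fibre of $Z_w$ over a pair $(\cT,D)$. Let $\Sigma\subset X$ be a non-empty finite set containing the support of $D$. Put $N_w=N\cap wNw^{-1}$; its roots sum to $\rho+w\rho$. All groups below are twisted by $\cT$.

A point of the fibre is an $N$-bundle with an $N_w$-reduction outside $\Sigma$. Functions on the cell are polynomials in ratios of Pl\"ucker coordinates with extremal denominators. So the poles of the reduction are bounded in terms of $D$. Take a sufficiently dominant $\kappa\in Q^\vee$, and at the points of $\Sigma$ enlarge $N[[z]]$ to $z^{-\kappa}N[[z]]z^\kappa$. Then the reduction extends to all of $X$. The resulting bundle for the enlarged $N_w$ is trivial, since its root line bundles have no $H^1$. Its automorphism group $\Gamma$ is unipotent, of dimension
\[|\Sigma|\,\la\rho+w\rho,\kappa\ra-\la\rho+w\rho,\mu\ra-(g-1)\dim N_w .\]
After trivializing this bundle, we recover the $N$-bundle from one point of the affine Grassmannian for each $x\in\Sigma$. Thus the fibre is $(\prod_{x\in\Sigma}Y_x)/\Gamma$, where
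\[Y_x=\bigl(z^{-\kappa}N[[z]]z^\kappa\cdot1\bigr)\cap\bigl(wN((z))w^{-1}\cdot z^{w\nu_x}\bigr).\]
The translate $w^{-1}z^\kappa Y_x$ lies in $G[[z]]z^\kappa\cap N((z))z^{w^{-1}\kappa+\nu_x}$. By \cite[Theorem 3.2]{MV} this intersection has dimension at most $\la\rho+w\rho,\kappa\ra+|\nu_x|$. So the fibre has dimension at most
\begin{equation}\label{fibre}
|\mu+\mu'|+(g-1)\dim N_w .
\end{equation}

{\bf C. Vanishing.} The line bundle $\cL$ is trivial on each of the two semi-infinite orbits containing $Y_x$, uniquely up to a scalar. Let $f_x$ be the ratio of the two trivializations. The pull-back of $V$ to $\prod Y_x$ is a constant sheaf tensored with the rank one local system of $\prod f_x^{\pm k}$.

The torus acts on the fibre of $\cL$ at $z^\nu$ by $\pm(\nu,\cdot)$. Hence $f_x$ is an eigenfunction of weight $\pm(w\nu_x,\cdot)$ for the adjoint torus, which acts on $Y_x$. If $\nu_x\notin Q_k$, then $f_x^k$ has non-trivial monodromy along some cocharacter in $P^\vee$. Its compactly supported cohomology on $Y_x$ is then zero, and so is that of $V$ on the whole fibre.

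Thus only divisors with all $\nu_x\in Q_k$ contribute. They exist only if $\theta_w\in Q_k$, that is, if $\mu-\mu'\in Q_k$. When they exist they form a closed subvariety, which is a product of symmetric powers of $X$ of total dimension $|\theta_w|_k$. By (\ref{fibre}), $H_c^j(Z_w,V)=0$ for $j>2d_w$, where
\[d_w=d-|w^{-1}\mu-w_0\mu|_k+(g-1)\dim N_w .\]
Now $d_{w_0}=d$, and $d_w<d$ for $w\ne w_0$ because $\mu$ is deep. This proves (i). It also shows that $H_c^{2d}(Z,V)=H_c^{2d}(Z_{w_0},V)$.

{\bf D. The leading stratum.} For $w=w_0$ the group $\Gamma$ is trivial, and $Z_{w_0}$ is the open Zastava space \cite{BFGM}. Let $Z^\circ$ be the locus where, at each point of the support of $D$, the coweight $-w_0\nu_x$ equals some $q_i\alpha_i^\vee$. Call $i$ the {\em colour} of the point. At such a point $Y_x$ consists of the elements $\exp(ue_{\alpha_i})\cdot1$, where $u\in\C((z))/\C[[z]]$ has a pole of order exactly $q_i$. So $Y_x\cong\C^*\times\C^{q_i-1}$.

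Hence $Z^\circ$ is smooth of dimension $d$, and $\pi_1,\pi_2$ have the stated properties on it. The remaining contributing divisors form a set of smaller dimension, so by (\ref{fibre}) their preimage has dimension less than $d$. Therefore $H_c^{2d}(Z,V)=H_c^{2d}(Z^\circ,V)$. Poincar\'e duality and (\ref{ext}) give (ii). $\Box$

\bigskip

Pull-back by $\pi_1$ or $\pi_2$ to $Z^\circ$ is fully faithful and preserves irreducibility. This gives the following.

\begin{corollary}\label{one}
Let $\cH$ be an irreducible local system on $\Bun_T^\mu$, $\mu\in\Xi$. Then
\[\sum_{\mu'\in\Xi}\ \sum_{\cH'}\dim\Hom(\Eis_!^\mu\cH,\Eis_*^{\mu'}\cH')\le1,\]
where $\cH'$ runs through the irreducible local systems on $\Bun_T^{\mu'}$.
\end{corollary}

\subsection{The top cohomology}

\begin{proposition}\label{bound}
Let $\mu\in P_k$ be deep and let $\cH$ have finite monodromy. Then $\Eis_!^\mu\cH\in D^{\le0}$ and $\Eis_*^\mu\cH\in D^{\ge0}$.
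\end{proposition}

{\bf Proof.} These complexes are the $!$- and $*$-extensions from the image $U$ of $\Bun_B^\mu$, which is open and of finite type. So we may work on $U$. The gerbe of $q$-th roots of $\cL$ over $U$ is the quotient of a scheme by a connected group, so \ref{dmod}(b) applies.

Since $\cH$ is unitary, the two complexes are Hermitian duals. Let $j$ be the top degree of $\Eis^\mu_!\cH$, and let $S$ be a simple quotient of $H^j\Eis^\mu_!\cH$. By \ref{dmod}(b), $S$ is also a submodule of the bottom cohomology $H^{-j}\Eis^\mu_*\cH$. The composition
\[\Eis^\mu_!\cH\longrightarrow S[-j]\longrightarrow\Eis^\mu_*\cH[-2j]\]
is non-zero on $H^j$. By Proposition \ref{scalar}(i), $j\le0$. $\Box$

\begin{proposition}\label{nonzero}
Let $\cH$ be a periodic local system that is irreducible on $\Bun_T^\mu$, with $\mu\in P_k$ deep. Then $H^0\Eis_!^\mu\cH\ne0$.
\end{proposition}

{\bf Proof.} Take $\mu'=\mu$ and $\cH'=w_0^*\cH$. By Propositions \ref{scalar} and \ref{bound} it suffices to show that $\pi_1^*H\cong\pi_2^*H'$ on $Z^\circ$. Let $\widetilde Z\to Z^\circ$ be the covering on which the points of $D$ of each colour are numbered.

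The bundle $w_0\cT'$ is obtained from $\cT$ by applying $\tau_\nu$, $\nu=-q_i\alpha_i^\vee$, at each point of colour $i$. So periodicity gives the required isomorphism on $\widetilde Z$, provided the identification of twists through $\Bun_G$ agrees with the one given by (\ref{root}). The former is a product, over the points of $D$, of trivializations of the bundles $\cN_\nu^{\,q}$. We must check that each is the $q$-th power of a trivialization of $\cN_\nu$.

As $(x,\cT)$ varies, the spaces $Y_x$ of colour $i$ form a stack $Y$ over $X\times\Bun_T^\mu$. The leading coefficient of $u$ makes $Y$ a bundle of affine spaces over the complement of the zero section in the root line of $\beta=\alpha_i-q_i\delta$. Since $t_\nu=s_\beta s_{\alpha_i}$, the bundle $\cN_\nu$ is a power of $\cL_\beta$. So it is trivial on $Y$. The automorphisms of $\cT$ act non-trivially on $\cL_\beta$, so invertible functions on $Y$ are constant. Hence every trivialization of $\cN_\nu^{\,q}$ on $Y$ is a $q$-th power.

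Thus $\Hom_{\widetilde Z}(\pi_1^*H,\pi_2^*H')$ is a line. The product of symmetric groups acts on it by a character, and it remains to see that this character is trivial. Enlarge $Z^\circ$ by allowing points of the same colour to collide. The enlarged stack is still smooth over the space of these divisors, because the fibre for one colour consists of the trivializations of a line bundle over a finite subscheme of $X$. Both local systems are defined on it. So the character is unramified along the diagonals, which means that transpositions act trivially. $\Box$

\section{Theta sheaves and the spaces of coinvariants}\label{proofs}

\subsection{Semisimplicity}\label{semis}

\begin{lemma}\label{pure}
For $M\in\cA$ and $\mu\in\Xi$, the complexes $\CT_!^\mu M$ and $\CT_*^\mu M$ are local systems with finite monodromy, placed in degree $0$.
\end{lemma}

{\bf Proof.} We have $w_0\mu-\mu\in Q_k$. By Lemma \ref{braden} and Corollary \ref{isper}, $\CT_*^\mu M$ is obtained from $\CT_!^\mu M$ by a fixed translation followed by $w_0^*$. So the two complexes have cohomology in the same degrees. By Lemma \ref{heis} it consists of local systems with finite monodromy.

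Let $\cH$ be the top cohomology of $\CT_!^\mu M$, in degree $j$. Adjunction gives a non-zero map $M\to\Eis_*^\mu\cH[-j]$, so $j\le0$ by Proposition \ref{bound}. Now let $\cH$ be the bottom cohomology of $\CT_*^\mu M$, in degree $j$. Adjunction gives a non-zero map $\Eis_!^\mu\cH[-j]\to M$, so $j\ge0$. $\Box$

\bigskip

{\bf Proof of Theorem \ref{main1}(i).} Let $\Phi M$ and $\Psi M$ be the restrictions of $\CT_*M$ and $\CT_!M$ to the components labelled by $\Xi$. By Lemma \ref{pure}, $\Phi$ and $\Psi$ are exact functors on $\cA$, and their values are semisimple. They differ by a fixed equivalence. By Proposition \ref{conserv} and periodicity they kill no non-zero object. In particular all objects of $\cA$ have finite length.

Let $\cH$ be irreducible and let $f:\cH\to\Phi M$ be non-zero. By adjunction and Proposition \ref{bound}, $f$ corresponds to a non-zero map $H^0\Eis_!\cH\to M$. Let $M_f\in\cA$ be its image. For each irreducible $\cH'$ with finite monodromy,
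\[\Hom(\Psi M_f,\cH')=\Hom(M_f,H^0\Eis_*\cH')\subset\Hom(\Eis_!\cH,\Eis_*\cH').\]
By Corollary \ref{one}, $\Psi M_f$ is irreducible. Hence $M_f$ is simple.

The map $f$ factors through $\Phi M_f$. So the sum $M'$ of all the $M_f$ satisfies $\Phi M'=\Phi M$. Hence $M'=M$, and $M$ is semisimple. $\Box$

\bigskip

The argument shows that $\Phi\Theta$ and $\Psi\Theta$ are irreducible for every theta sheaf $\Theta$. It also shows that either of them determines $\Theta$. Indeed, suppose that $\Phi\Theta\cong\Phi\Theta'\cong\cH$, and take for $f$ the diagonal map to $\Phi(\Theta\oplus\Theta')$. Then the simple module $M_f$ projects non-trivially to both summands, so $\Theta\cong\Theta'$. By Lemma \ref{heis} there are therefore at most $|\Xi|\,|A|^{2g}$ theta sheaves.

\subsection{Construction of the theta sheaves}

{\bf Proof of Theorem \ref{main1}(ii), (iii).} Let $\mu\in\Xi$, and let $\cH$ be a periodic local system that is irreducible on $\Bun_T^\mu$. Fix a non-zero dominant $\nu\in Q_k$ and put $\mu_r=\mu+r\nu$. We claim that $H^0\Eis_!^{\mu_r}\cH$ is admissible for large $r$.

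Using the maps $a:X\times\Bun_B^{\mu_r}\to\cB$, put
\[F_r=a_!b^*(\cO_X\boxtimes\cH)[\epsilon(\mu_r)].\]
By Lemma \ref{commute}, periodicity and (\ref{lengths}),
\[F_{r+1}\cong J_{t_{-\nu}}F_r\,[\ell_k(t_{-\nu})].\]
Let $j_r$ be the top degree of $F_r$. By Lemma \ref{gallery}(iii), $j_{r+1}\le j_r$ and $H^{j_r}F_{r+1}$ is admissible.

Let $\pi:\cB\to X\times\Bun_G$ be the projection, with fibre $G/B$. Then $\pi_!F_r=\cO_X\boxtimes\Eis_!^{\mu_r}\cH$. By Propositions \ref{bound} and \ref{nonzero} this complex has top degree $0$. Hence $j_r\ge-n$, and the sequence $j_r$ stabilizes. So for large $r$ the top cohomology of $F_r$ is admissible.

In particular it is $s$-constant for all simple reflections of $W$. Therefore it is the pull-back of a module on $X\times\Bun_G$, and that module is the top cohomology of $\pi_!F_r$. So it equals $\cO_X\boxtimes H^0\Eis_!^{\mu_r}\cH$, which proves the claim.

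There are finitely many pairs $(\mu,\cH)$ to consider. After replacing $\Xi$ by $\Xi+r\nu$ we may therefore assume that all the modules $M=H^0\Eis_!^\mu\cH$ are admissible. They are non-zero. The identity of $M$ corresponds to a map $f:\cH\to\Phi M$ with $M_f=M$. By \ref{semis}, $M$ is simple and $\Phi M\cong\cH$. We have constructed $|\Xi|\,|A|^{2g}$ pairwise non-isomorphic theta sheaves. By the bound in \ref{semis} there are no others. $\Box$

\subsection{The multiplicities}\label{last}

{\bf Proof of Theorem \ref{main2}.} By Proposition \ref{isadm}, Theorem \ref{main1} and (\ref{reduction}), $\Delta(\lambda)$ is a finite direct sum of modules $\Theta_\lambda$. These are simple and pairwise non-isomorphic. They are regular and of geometric origin, since intertwining functors preserve both properties. It remains to show that
\[\Hom(\Delta(\lambda),\Theta_\lambda)=\Gamma(\Theta_\lambda).\]

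By (\ref{verma}) and \ref{reps}(b), it suffices to prove that every map
\[\Delta\bigl(M(\lambda_1),\dots,M(s_\beta\cdot\lambda_i),\dots,M(\lambda_m)\bigr)\longrightarrow\Theta_\lambda\]
is zero, where $\beta$ is simple in the integral root system of $\lambda_i$. By Lemma \ref{gallery}(i) there are a minimal $y$ and a simple reflection $s$ with $yy_i^{-1}\beta=\alpha_s$. Apply the equivalence $J_yJ_{y_i}^{-1}$ at $x_i$. By Lemma \ref{twisting}, the source becomes the localization of Verma modules with the weight $sy\cdot\lambda_i^0$ at $x_i$. The target becomes $s$-constant, because $\Theta$ is admissible.

By (\ref{verma}) the map is now a global section of the target, taken with the twist of the source. Along the fibres of $\pi_s$ this sheaf is a pull-back tensored with $\cO(j)$, where $j=\la sy\cdot\lambda_i^0,\alpha_s^\vee\ra<0$. So it has no sections. $\Box$

\subsection{Remarks}

(i) Theorem \ref{main1}(iii) is an integral representation. At a general bundle $E$, the local system of $\Theta=H^0\Eis_!^\mu\cH$ has fibre
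\[H_c^{\,\epsilon(\mu)-2n(g-1)}\bigl(\{B\text{-reductions of }E\text{ of degree }\mu\},\ H\bigr),\]
with the Gauss--Manin connection. The passage from $\Theta$ to $\Theta_\lambda$ adds one Euler integral for each letter in reduced words of the $y_i$.

(ii) For $q=1$ the only theta sheaf is $\cL^k$, and Theorem \ref{main2} becomes (\ref{classical}). For $G=SL_2$ and the trivial type, there is one theta sheaf if $q$ is odd, and there are $2^{2g+1}$ if $q$ is even.

(iii) When there is one theta sheaf, the generic rank of $\Delta(\lambda)$ is the product of the rank of $\Theta_\lambda$ and of $\dim\Gamma(\Theta_\lambda)$. The first factor sees the weights only through the $y_i$, and the level only modulo $\Z$. This gives a structural reason for a product decomposition of the kind found in \cite{FM}, where the fusion rules split into an $\mathfrak{osp}(1|2)$ part and an $\mathfrak{sl}_2$ part.

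\begin{thebibliography}{99}

\bibitem{AL} Alekseev V., Liu J., {\em Vector bundles of coinvariants for admissible affine vertex operator algebras}, arXiv:2609.09154.

\bibitem{A1} Arakawa T., {\em Associated varieties of modules over Kac--Moody algebras and $C_2$-cofiniteness of $W$-algebras}, Int. Math. Res. Not. (2015), no. 22.

\bibitem{A2} Arakawa T., {\em Rationality of admissible affine vertex algebras in the category $\cO$}, Duke Math. J. {\bf 165} (2016).

\bibitem{A3} Arakawa T., {\em Two-sided BGG resolutions of admissible representations}, Represent. Theory {\bf 18} (2014).

\bibitem{AEL} Arakawa T., van Ekeren J., Li H., {\em Modular invariance of characters of quasi-lisse vertex algebras}, arXiv:2605.29921.

\bibitem{BL} Beauville A., Laszlo Y., {\em Conformal blocks and generalized theta functions}, Comm. Math. Phys. {\bf 164} (1994).

\bibitem{BLS} Beauville A., Laszlo Y., Sorger C., {\em The Picard group of the moduli of $G$-bundles on a curve}, Compositio Math. {\bf 112} (1998).

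\bibitem{BB} Beilinson A., Bernstein J., {\em A generalization of Casselman's submodule theorem}, Progr. Math. {\bf 40} (1983).

\bibitem{BBD} Beilinson A., Bernstein J., Deligne P., {\em Faisceaux pervers}, Ast\'erisque {\bf 100} (1982).

\bibitem{BD} Beilinson A., Drinfeld V., {\em Quantization of Hitchin's integrable system and Hecke eigensheaves}, preprint.

\bibitem{Be} Beraldo D., {\em On the geometric Ramanujan conjecture}, arXiv:2103.17211.

\bibitem{BFS} Bezrukavnikov R., Finkelberg M., Schechtman V., {\em Factorizable sheaves and quantum groups}, Lecture Notes in Math. {\bf 1691} (1998).

\bibitem{BFGM} Braverman A., Finkelberg M., Gaitsgory D., Mirkovi\'c I., {\em Intersection cohomology of Drinfeld's compactifications}, Selecta Math. {\bf 8} (2002).

\bibitem{BG} Braverman A., Gaitsgory D., {\em Geometric Eisenstein series}, Invent. Math. {\bf 150} (2002).

\bibitem{De} Deligne P., {\em Un th\'eor\`eme de finitude pour la monodromie}, Progr. Math. {\bf 67} (1987).

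\bibitem{DG} Drinfeld V., Gaitsgory D., {\em Geometric constant term functor(s)}, Selecta Math. {\bf 22} (2016).

\bibitem{Fa} Faltings G., {\em A proof for the Verlinde formula}, J. Algebraic Geom. {\bf 3} (1994).

\bibitem{FM} Feigin B., Malikov F., {\em Modular functor and representation theory of $\widehat{\mathfrak{sl}}_2$ at a rational level}, Contemp. Math. {\bf 202} (1997).

\bibitem{FL} Finkelberg M., Lysenko S., {\em Twisted geometric Satake equivalence}, J. Inst. Math. Jussieu {\bf 9} (2010).

\bibitem{FB} Frenkel E., Ben-Zvi D., {\em Vertex algebras and algebraic curves}, 2nd ed., AMS, 2004.

\bibitem{Gi} Ginzburg V., {\em The global nilpotent variety is Lagrangian}, Duke Math. J. {\bf 109} (2001).

\bibitem{KW} Kac V., Wakimoto M., {\em Modular invariant representations of infinite-dimensional Lie algebras and superalgebras}, Proc. Nat. Acad. Sci. USA {\bf 85} (1988); {\em Classification of modular invariant representations of affine algebras}, Adv. Ser. Math. Phys. {\bf 7} (1989).

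\bibitem{KP} Kazhdan D., Patterson S., {\em Metaplectic forms}, Publ. Math. IH\'ES {\bf 59} (1984).

\bibitem{Ku} Kubota T., {\em On automorphic functions and the reciprocity law in a number field}, Kyoto University, 1969.

\bibitem{KNR} Kumar S., Narasimhan M.S., Ramanathan A., {\em Infinite Grassmannians and moduli spaces of $G$-bundles}, Math. Ann. {\bf 300} (1994).

\bibitem{LS} Laszlo Y., Sorger C., {\em The line bundles on the moduli of parabolic $G$-bundles over curves and their sections}, Ann. Sci. \'ENS {\bf 30} (1997).

\bibitem{LY} Lusztig G., Yun Z., {\em Endoscopy for Hecke categories, character sheaves and representations}, Forum Math. Pi {\bf 8} (2020).

\bibitem{L1} Lysenko S., {\em Moduli of metaplectic bundles on curves and theta-sheaves}, Ann. Sci. \'ENS {\bf 39} (2006).

\bibitem{L2} Lysenko S., {\em Geometric Eisenstein series: twisted setting}, J. Eur. Math. Soc. {\bf 19} (2017).

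\bibitem{MV} Mirkovi\'c I., Vilonen K., {\em Geometric Langlands duality and representations of algebraic groups over commutative rings}, Ann. of Math. {\bf 166} (2007).

\bibitem{Sa} Saito M., {\em Mixed Hodge modules}, Publ. RIMS {\bf 26} (1990).

\bibitem{SYZ} Shan P., Yan W., Zhu Y., {\em Elliptic coinvariants of quasi-lisse vertex operator algebras}, arXiv:2611.36266.

\end{thebibliography}
\end{document}
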